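\documentclass[12pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbI}{\mathbb{I}}
\newcommand{\h}{\mathrm{h}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{An Inverse Theorem for Moderate Doubling\\ in Abelian Groups}
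\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a finite set $A$ in an abelian group satisfies $|A+A|\leq K|A|$. We prove that for each $\epsilon>0$, some subset $A'\subseteq A$ with $|A'|\geq \frac14K^{-1-\epsilon}|A|$ has $|kA'|\leq k^{C_\epsilon\log(2K)}|A'|$ for all $k\geq1$. Neither the exponent $1$ nor the order $\log K$ can be lowered. The theorem has content as soon as $|A+A|\leq|A|^{2-\eta}$, so it solves the inverse problem for sets of moderate doubling in the integers and in every other abelian group. Cohen and Zakharov recently solved this problem in $\mathbb{F}_2^n$. Our proof uses only inequalities for Shannon entropy.
\end{abstract}

\section{Introduction}
The sumset of a finite nonempty subset $A$ of an abelian group $G$ has between $|A|$ and $|A|^2$ elements. At the bottom of this range, the theorems of Freiman \cite{Freiman} and Green and Ruzsa \cite{GR} describe $A$ in terms of subgroups and progressions. Our subject is the rest of the range. We say that $A$ has \textit{moderate doubling} if
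\[|A+A|\leq|A|^{2-\eta}\]
for a fixed, possibly very small, $\eta>0$. One example is a set of $N$ random integers from $[1,N^{2-\eta}/2]$. Another is a union of $N^{1-\eta}$ generic translates of an arithmetic progression of length $N^\eta$. A third is the cube $\{0,1\}^n\subseteq\mathbb{Z}^n$, or its image under a generic homomorphism to $\mathbb{Z}$.

In each example, a polynomially large part of $A$ has slowly growing iterated sumsets. Write $kA$ for the sum of $k$ copies of $A$. Following Sanders \cite{Sanders}, we say that $A$ has \textit{polynomial growth of order $d$} if $|kA|\leq k^d|A|$ for all $k\geq1$. Sets with this property have strong algebraic structure (see Section \ref{applications}), so the inverse problem can be posed as follows.

\begin{question}[Inverse problem for moderate doubling]\label{mainquestion}
Suppose that $|A+A|\leq|A|^{2-\eta}$. Must $A$ have a subset of size $\Omega(|A|^{c(\eta)})$, with $c(\eta)>0$, that has polynomial growth of order $O_\eta(\log|A|)$?
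\end{question}

The known forms of Freiman's theorem do not reach this far. If $|A+A|\leq K|A|$, then Raghavan \cite{Raghavan}, improving on bounds of Sanders and Konyagin \cite{Sanders}, covers $A$ by $\exp(O(\log K\log\log K))$ translates of a convex coset progression. This bound exceeds $|A|$ whenever $K$ is a fixed power of $|A|$. In groups of bounded torsion, Gowers, Green, Manners, and Tao \cite{GGMT,GGMT2} cover $A$ by $K^{O(1)}$ cosets of a subgroup, which is informative only when $K$ is a small power of $|A|$. For arbitrary $\eta$, the strongest result we know of is the following theorem of Cohen and Zakharov, which sharpens a lemma of Bateman and Katz \cite[Section 5]{BK}.

\begin{theorem}[\cite{CZ}, Theorem 1.1]\label{CZtheorem}
Let $\epsilon>0$, and let $A\subseteq\mathbb{F}_2^n$ satisfy $|A+A|\leq|A|^{2-\eta}$. Then some coset of a subspace of size $|A|^{O_\epsilon(1)}$ contains at least $|A|^{\eta-\epsilon}$ elements of $A$.
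\end{theorem}

Its proof uses an identity special to characteristic $2$, the main theorem of \cite{GGMT}, and repeated passage to quotients by finite subgroups. None of these is available in $\mathbb{Z}$. Our main result holds in all abelian groups and for all doubling constants.

\begin{theorem}\label{main}
For every $\epsilon>0$ there is a constant $C_\epsilon$ with the following property. If $A$ is a finite nonempty subset of an abelian group and $|A+A|\leq K|A|$, then there is a set $A'\subseteq A$ such that
\[|A'|\geq\frac{|A|}{4K^{1+\epsilon}}\qquad\text{and}\qquad|kA'|\leq k^{C_\epsilon\log(2K)}|A'|\quad\text{for all }k\geq1.\]
\end{theorem}

Taking $K=|A|^{1-\eta}$ answers Question \ref{mainquestion} affirmatively, with any $c(\eta)<\eta$.

Both parameters are essentially optimal. If $A$ is the product of a finite group with a basis of $\mathbb{Z}^K$, then a subset with polynomial growth of order $d$ involves at most $d+1$ basis vectors, and so has at most $(d+1)|A|/K$ elements. If $A=\{1,\dots,N\}^d$ and $N$ is large, then we may take $K=2^d$, and every subset of density $\Omega_d(1)$ has growth of order at least $d$.

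We will prove a more general statement about two sets. Theorem \ref{main} is the case $B=A$, with $\epsilon/2$ in place of $\epsilon$.

\begin{theorem}\label{asymmetric}
Let $\epsilon>0$ and let $A,B$ be finite nonempty subsets of an abelian group. Set
\[K=\frac{|A+B|}{|B|}\qquad\text{and}\qquad L=\frac{|A+B|^2}{|A||B|}.\]
Then some $A'\subseteq A$ with $|A'|\geq|A|/(4KL^\epsilon)$ has polynomial growth of order $O_\epsilon(\log(2L))$.
\end{theorem}

\subsection{Applications and Related Results}\label{applications}
A \textit{convex coset progression} of dimension $r$ is a set $H+\phi(\mathbb{Z}^r\cap Q)$, where $H$ is a finite subgroup of $G$, $\phi:\mathbb{Z}^r\to G$ is a homomorphism, and $Q\subseteq\mathbb{R}^r$ is a symmetric convex body. Sanders \cite[Theorem 2.7]{Sanders} proved that if $X$ has polynomial growth of order $d\geq2$, then $X-X$ lies in a convex coset progression of dimension $O(d\log^2d)$ and size at most $\exp(O(d\log^2d))|X|$. This lets us restate our conclusion algebraically.

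\begin{corollary}\label{structure}
Let $A$ and $A'$ be as in Theorem \ref{main}, and put $d=2+C_\epsilon\log(2K)$.
\begin{enumerate}
\item[(i)] The group generated by $A'-A'$ has torsion-free rank at most $d$.
\item[(ii)] There is a convex coset progression of dimension $O(d\log^2d)$ and size at most $\exp(O(d\log^2d))|A|$ such that one translate of it contains $A'$, and at most $4K^{2+\epsilon}$ translates of it cover $A$.
\end{enumerate}
\end{corollary}
\begin{proof}
If the rank is $r$, then $|kA'|\geq\binom{k+r}{r}$, and (i) follows on letting $k\to\infty$. For (ii), apply Sanders' theorem to $A'$. Since $|A+A'|\leq4K^{2+\epsilon}|A'|$, Ruzsa's covering lemma \cite[Lemma 2.14]{TV} covers $A$ by at most $4K^{2+\epsilon}$ translates of $A'-A'$.
\end{proof}

For $G=\mathbb{Z}^n$, part (i) with a subset of density $K^{-O(1)}$ is the weak Polynomial Freiman-Ruzsa theorem of \cite{GMT,GGMT}. We obtain the exponent $1+\epsilon$, without reducing modulo $2$.

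A power saving in any iterated sumset is enough for the same conclusion.

\begin{corollary}\label{manysums}
Let $m\geq2$ and $\eta,\epsilon>0$. If $|mA|\leq|A|^{m-\eta}$, then $A$ has a subset of size at least $\frac14|A|^{\eta/(m-1)-\epsilon}$ with polynomial growth of order $O_{m,\epsilon}(\log(2|A|))$.
\end{corollary}
\begin{proof}
Some $1\leq j<m$ has $|A+jA|\leq|A|^{1-\eta/(m-1)}|jA|$. Apply Theorem \ref{asymmetric} with $B=jA$ and with $\epsilon/m$ in place of $\epsilon$, noting that $L\leq|A|^m$.
\end{proof}

Conversely, if $|A'|\geq|A|^c$ and $A'$ has polynomial growth of order $C\log|A|$, then $|mA'|\leq|A'|^{m-1}$ for some $m=O_{c,C}(1)$. Up to passing to polynomially large subsets, then, polynomial growth is the only way for an iterated sumset to fall short of its maximum size by a power.

\section{Notation and Strategy of Proof}
\subsection{Definitions and Notation}
All random variables take finitely many values. We write $\bbH$ for Shannon entropy and $\bbI$ for mutual information. Logarithms are natural, except that $\log_2$ has base $2$. Implied constants depend only on their subscripts.

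We will condition very often, so it is convenient to treat the conditioning as part of the data.

\begin{definition}[Sources]
A \textit{source} $\sX=(X|S)$ consists of a $G$-valued random variable $X$ and a jointly distributed \textit{side variable} $S$. Its entropy is $\h(\sX)=\bbH(X|S)$. We identify two sources if they give the same distribution to the conditional law of $X$. A random variable is a source with a constant side variable.

The sum $\sX+\sY$ is formed by taking independent copies of the two sources, adding the $G$-valued variables, and retaining both side variables. We write $k\sX$ for the sum of $k$ copies of $\sX$. For $a\in\mathbb{Z}$, we write $a\cdot\sX$ for the image of $\sX$ under multiplication by $a$, and $-\sX=(-1)\cdot\sX$. We write $\sX\preceq\sY$ if $\sY=\sX+\sX'$ for some source $\sX'$.

A \textit{refinement} of $\sX$ is a source of the form $\sX'=(X|S,T)$. Its \textit{cost} is $\h(\sX)-\h(\sX')=\bbI(X;T|S)$.
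\end{definition}

\begin{definition}[Entropy increments]
For sources $\sX=(X|S)$ and $\sN=(N|S')$, taken independent, we set
\[\Phi(\sX,\sN)=\h(\sX+\sN)-\h(\sN)=\bbI(X;X+N|S,S'),\qquad\d(\sX)=\Phi(\sX,\sX).\]
\end{definition}

Thus $\d(\sX)=\h(2\sX)-\h(\sX)$ plays the role of $\log K$. If $\sN$ is uniform on a subgroup, then $\Phi(\sX,\sN)$ is the entropy of $\sX$ in the quotient, and this is a good picture to keep in mind in general. The function $\Phi$ is increasing and subadditive in its first argument, decreasing in its second, and obeys the triangle inequality. These facts are proved in Appendix \ref{appendix}, and we use them without comment.

\begin{definition}[Stability]
Let $1<M<2$. A pair of sources $(\sX_1,\sX_2)$ is \textit{$M$-stable} if, whenever $\sX_1'$ and $\sX_2'$ are refinements of $\sX_1$ and $\sX_2$ with costs $c_1$ and $c_2$,
\[\h(\sX_1+\sX_2)-\h(\sX_1'+\sX_2')\leq\frac M2(c_1+c_2).\]
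A source $\sX$ is $M$-stable if the pair $(\sX,\sX)$ is.
\end{definition}

Every pair satisfies this inequality with $M=2$, while the uniform distribution on a finite subgroup satisfies it with $M=1$. Stable sources will be our replacement for finite subgroups.

\subsection{Strategy of Proof}
We have two tasks: to show that stable sources grow polynomially, and to find a stable source that accounts for almost all of the additive interaction between $A$ and $B$.

\textbf{Part 1: Growth.} Stable sources arise from minimizing a penalized entropy functional, as in \cite{GGMT}. The use of such minimizers to control iterated sums is due to Raghavan \cite{Raghavan}. In our language, his argument gives a bound of the form
\[\d(2^i\sW)\leq M^i\d(\sW).\]
This yields polynomial growth for about $1/(M-1)$ doublings, at a cost that is also proportional to $1/(M-1)$. We need $M$ to be a constant, and we need polynomial growth for all $i$.

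To get it, we add to $\sW$ a chain of its dilates by powers of $2$. If the doubling of the resulting source ever became large, we could build $n$ almost independent variables whose sum is also a sum of only $O(\log n)$ dilates. We show that stability forbids this. The variables are partial sums of an array, as in \cite{GGMT2}. The role that torsion plays there is taken by binary expansions, which Bukh \cite{Bukh} used to bound sums of dilates.

\begin{proposition}\label{growth}
There are absolute constants $M\in(1,2)$ and $C_0$ such that the following holds. Let $\sW=(W|S)$ be $M$-stable and let $0<\epsilon<1$. Then there are finite sets $P_s\subseteq G$, indexed by the values of $S$, such that $\P(W\in P_S)\geq1-\epsilon$ and
\[|kP_s|\leq\exp\big(\h(\sW)+C_0\epsilon^{-1}\d(\sW)\log k\big)\quad\text{for all $s$ and all }k\geq2.\]
\end{proposition}

\textbf{Part 2: The Exponent.} A single minimization loses a factor $K^{O(1)}$, which is too much for Question \ref{mainquestion}. We therefore measure entropy modulo all stable sources of controlled size at once. In this quotient, every doubling multiplies entropy by at least $M$. We then show that it must multiply entropy by exactly $2$.

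Like Cohen and Zakharov \cite{CZ}, we follow the doubling ratio as we pass to sums and fibres. These are also the two transforms in Ar\i kan's channel polarization \cite{Arikan}. In place of the characteristic $2$ endgame, we use an entropic form of the Croot-Sisask sampling argument \cite{CS}. The outcome is the following counterpart of \cite[Corollary 1.3]{CZ}.

\begin{proposition}\label{exponent}
Let $1<M<2$ and $\epsilon>0$. Let $X,Y$ be $G$-valued random variables, and put $D=\Phi(X,Y)+\Phi(Y,X)$. Then there is an $M$-stable source $\sW$ with
\[\Phi(X,\sW)\leq\Phi(X,Y)+\epsilon D\qquad\text{and}\qquad\Phi(\sW,X)=O_{M,\epsilon}(D).\]
\end{proposition}

We first explain how the two propositions combine.

\begin{proof}[Proof of Theorem \ref{asymmetric}, assuming Propositions \ref{growth} and \ref{exponent}]
It suffices to prove the theorem with $L^{4\epsilon}$ in place of $L^\epsilon$, for $\epsilon\leq1/2$. Let $X$ and $Y$ be uniform on $A$ and $B$. Then $\Phi(X,Y)\leq\log K\leq\log L$ and $D\leq\log L$. Apply Proposition \ref{exponent} with the constant $M$ of Proposition \ref{growth}. The resulting source $\sW=(W|S)$ satisfies
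\[\h(\sW)\leq\log|A|+O_\epsilon(\log L),\qquad\d(\sW)\leq\Phi(\sW,X)+\Phi(X,\sW)=O_\epsilon(\log L).\]
Let $P_s$ be the sets from Proposition \ref{growth}, and let $E$ be the event $W\in P_S$. With $X$ independent of $(W,S)$,
\[\P(E)\,\bbI(X;X+W|S,E)\leq\bbI(X;X+W|S,1_E)\leq\Phi(X,\sW)+\log2.\]
Since $\bbH(X|S,E)=\log|A|$, it follows that
\[\bbH(X|X+W,S,E)\geq\log|A|-\frac{\log K+\epsilon\log L+\log2}{1-\epsilon}\geq\log\frac{|A|}{4KL^{4\epsilon}}.\]
Given $E$, $S=s$ and $X+W=z$, the variable $X$ lies in $A\cap(z-P_s)$. So one of these sets, say $A'$, has at least $|A|/(4KL^{4\epsilon})$ elements. For $k\geq2$ we have $|kA'|\leq|kP_s|\leq k^{O_\epsilon(\log L)}|A|$, and $|A|\leq4L^3|A'|$. Hence $A'$ has polynomial growth of order $O_\epsilon(\log(2L))$.
\end{proof}

\section{Obtaining a Stable Source}
In this section $M\in(1,2)$ is arbitrary, and ``stable'' means $M$-stable. We begin with closure properties. The proof is a chain rule argument of the kind used for tensorization in network information theory (see for instance \cite{GN}), and is closely related to the fibring lemma of \cite{GMT}.

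\begin{lemma}\label{closure}
If $(\sX_1,\sX_2)$ and $(\sY_1,\sY_2)$ are stable pairs, then so are $(\sX_1+\sY_1,\sX_2+\sY_2)$ and $(a\cdot\sX_1,a\cdot\sX_2)$ for $a\in\mathbb{Z}$. In particular, $\sX_1+\sX_2$ is a stable source, and sums and dilates of stable sources are stable.
\end{lemma}
\begin{proof}
Write $\sX_i+\sY_i=(X_i+Y_i|S_i)$, and consider refinements by variables $T_i$. We may generate $T_i$ from $(X_i+Y_i,S_i)$ using fresh randomness, and take the data for $i=1$ and $i=2$ to be independent. With $S=(S_1,S_2)$ and $T=(T_1,T_2)$, the entropy of the sum drops by
\[\bbI(X_1+X_2+Y_1+Y_2;T|S)\leq\bbI(X_1+X_2;T|S)+\bbI(Y_1+Y_2;T,X_1,X_2|S).\]
Apply stability to the refinements $(X_i|S_i,T_i)$ and $(Y_i|S_i,T_i,X_i)$. The right side is at most
\[\frac M2\sum_{i=1}^2\big(\bbI(X_i;T_i|S_i)+\bbI(Y_i;T_i|S_i,X_i)\big)=\frac M2\sum_{i=1}^2\bbI(X_i+Y_i;T_i|S_i),\]
as required. For dilates, generate $T_i$ from $aX_i$ and the side variable $S_i$ of $\sX_i$. Then $\bbI(aX_1+aX_2;T|S)\leq\bbI(X_1+X_2;T|S)$, while $\bbI(X_i;T_i|S_i)=\bbI(aX_i;T_i|S_i)$. Finally, adding the stable pairs $(\sX_1,\sX_2)$ and $(\sX_2,\sX_1)$ shows that $\sX_1+\sX_2$ is stable.
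\end{proof}

\begin{lemma}\label{iterate}
Let $\sV$ be stable, let $\sV'$ be a refinement of $\sV$ with cost $c$, and let $\sN$ be any source. For every $i\geq0$,
\begin{enumerate}
\item[(i)] $\h(2^i\sV)-\h(2^i\sV')\leq M^ic$,
\item[(ii)] $\Phi(2^i\sV,2^i\sN)\leq M^i\Phi(\sV,\sN)$,
\item[(iii)] $\Phi(\sV,2^{i+1}\sV)\leq(M/2)^i\d(\sV)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows by induction, since $2^i\sV'$ is a refinement of the stable source $2^i\sV$. For (ii), refine $\sV$ by revealing $V+N$ and the side variable of $\sN$. This costs $\Phi(\sV,\sN)$. The $2^i$ revealed values determine their sum, so the left side of (i) is at least $\Phi(2^i\sV,2^i\sN)$. For (iii), note that
\[2^i\Phi(\sV,2^{i+1}\sV)\leq\sum_{l=2^i}^{2^{i+1}-1}\Phi(\sV,l\sV)=\Phi(2^i\sV,2^i\sV),\]
and apply (ii).
\end{proof}

The next lemma is our version of the minimization in \cite{GGMT,Raghavan}.

\begin{lemma}\label{minimize}
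Every source $\sY$ has refinements $\sY_1,\sY_2$, with costs $c_1,c_2$, such that $\sW=\sY_1+\sY_2$ is stable and
\begin{equation}\label{minimality}
\h(\sW)+\frac M2(c_1+c_2)\leq\h(2\sY).
\end{equation}
Moreover, with $d=\d(\sY)$,
\[\h(\sW)\leq\h(\sY)+d,\qquad\d(\sW)\leq2d,\qquad\Phi(\sW,\sY)\leq2d,\qquad\Phi(\sY,\sW)\leq\frac{M}{M-1}d.\]
\end{lemma}
\begin{proof}
We minimize the left side of (\ref{minimality}) over all pairs of refinements. To see that the minimum exists, suppose that $Y$ takes $m$ values. When one refinement is fixed, the functional is the average of a continuous function of the conditional laws of the other. By Carath\'eodory's theorem, applied for each value of the original side variable, we may assume that the new side variable takes at most $m+1$ values. Doing this for each refinement in turn reduces the problem to a compact set.

A refinement of a refinement is a refinement, and costs add, so a minimizing pair is stable. By Lemma \ref{closure}, so is $\sW$. Comparison with the trivial refinements gives (\ref{minimality}), and hence the bound on $\h(\sW)$. It also gives
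\[0\leq\Phi(\sY_1,\sY_2)+\Phi(\sY_2,\sY_1)=2\h(\sW)-2\h(\sY)+c_1+c_2\leq2d-(M-1)(c_1+c_2).\]
Therefore $\d(\sW)\leq\Phi(\sY_1,\sY_2)+\Phi(\sY_2,\sY_1)\leq2d$, and $c_i\leq d/(M-1)$ for some $i$. For this $i$, we have $\Phi(\sY,\sW)\leq\Phi(\sY,\sY_i)\leq d+c_i$. Lastly, $\Phi(\sW,\sY)\leq\Phi(\sY_1,\sY)+\Phi(\sY_2,\sY)\leq2d$ by Lemma \ref{calculus}(iv).
\end{proof}

\section{Polynomial Growth from Stability}
The aim of this section is Proposition \ref{growth}. We fix the absolute constants
\[u=11,\qquad q=2^u,\qquad J=q-1,\qquad n=2^J,\qquad R=2(n+3u+3).\]
Given an $M$-stable source $\sW$, put $e=3J\d(\sW)$ and define
\[\sV_s=\sum_{0\leq l<(s+1)J}2^{s-\lfloor l/J\rfloor}\big(2^l\cdot\sW\big),\qquad s\geq0.\]
That is, $\sV_s$ contains $2^{s-\lfloor l/J\rfloor}$ independent copies of the dilate $2^l\cdot\sW$. It is $M$-stable by Lemma \ref{closure}.

\begin{lemma}\label{chain}
The following hold for all $s\geq0$.
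\begin{enumerate}
\item[(i)] $2^j\cdot\sV_s\preceq\sV_{s+1}$ for $0\leq j\leq J$.
\item[(ii)] $\sV_{s+1}=2\sV_s+\sE_s$ for a source $\sE_s$ with $\Phi(\sE_s,\sV_s)\leq e$. Also, $\h(\sV_0)\leq\h(\sW)+e$.
\item[(iii)] $\d(\sV_0)\leq e$ and $\d(\sV_{s+1})\leq M\d(\sV_s)+e$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), compare multiplicities, using $\lfloor(l+j)/J\rfloor\leq\lfloor l/J\rfloor+1$. Next, Lemma \ref{calculus}(v) gives $\h(2\cdot\sW+2\sW)\leq\h(2\sW)+2\d(\sW)$, so $\Phi(2\cdot\sW,\sW)\leq3\d(\sW)$. By data processing, $\Phi(2^{l+1}\cdot\sW,2^l\cdot\sW)\leq3\d(\sW)$ for all $l\geq0$. The source $\sE_s$ is the sum of the $J$ dilates with $(s+1)J\leq l<(s+2)J$. Adding them to $\sV_s$ in increasing order proves the first claim in (ii), and the second is proved in the same way. For (iii), we have $\d(\sV_0)\leq\sum_{l<J}\d(2^l\cdot\sW)\leq e$ and
\[\d(\sV_{s+1})\leq\Phi(2\sV_s,2\sV_s)+\Phi(\sE_s,\sV_s)\leq M\d(\sV_s)+e\]
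by Lemma \ref{iterate}(ii).
\end{proof}

The recursion in (iii) permits $\d(\sV_s)$ to increase slowly forever. We now show that it does not.

\begin{proposition}\label{bounded}
There are absolute constants $M\in(1,2^{1/4}]$ and $C_1$ such that $\d(\sV_s)\leq C_1e$ for every $M$-stable source $\sW$ and every $s\geq0$.
\end{proposition}
\begin{proof}
If not, there is a sequence of counterexamples with $M\to1$ and $C_1\to\infty$, and $o(1)$ will refer to this sequence. By Lemma \ref{chain}(iii), each counterexample has $e>0$. We measure all entropies in units of $C_1e$, so that $e=o(1)$.

\textbf{Step 1: A range of constant doubling.} Let $t$ be the first index with $\d(\sV_t)>1$. By Lemma \ref{chain}(iii), we eventually have $t>R$, and $\d(\sV_s)=1-o(1)$ for $t-R\leq s<t$. Put $\sV=\sV_{t-R}$ and $h_0=\h(\sV)$. Then
\begin{equation}\label{linear}
\h(\sV_{t-R+i})=h_0+i+o(1)\quad\text{and}\quad\h(2^i\sV)=h_0+i+o(1)\qquad(0\leq i\leq R).
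\end{equation}
The first estimate is immediate from Lemma \ref{chain}(ii). For the second, note that $\sV_{t-R+i}$ is obtained from $2^i\sV$ by adding fewer than $2^i$ sources $\sE_s$. If we add them in increasing order of $s$, each raises the entropy by at most $e$.

\textbf{Step 2: Almost independent partial sums.} Take independent copies $V_\omega$ of $\sV$, indexed by $\omega\in\{0,1\}^n$. For the rest of the proof, $\bbH$ and $\bbI$ are conditioned on all of their side variables. Define
\[\Sigma=\sum_\omega V_\omega,\qquad A_i=\sum_{\omega:\,\omega_i=1}V_\omega,\qquad B_k=A_1+\dots+A_k.\]
By (\ref{linear}), $\bbI(A_i;\Sigma)=\h(2^n\sV)-\h(2^{n-1}\sV)=1+o(1)$.

Let $\mathcal{C}_i$ be the list of the $2^{n-1}$ sums $V_\omega+V_{\omega'}$ in which $\omega$ and $\omega'$ differ only in coordinate $i$. Revealing one such sum refines a copy of $\sV$ at cost $\d(\sV)\leq1$. So Lemma \ref{iterate}(i) gives $\bbI(A_i;\mathcal{C}_i)\leq M^{n-1}=1+o(1)$. But $\mathcal{C}_i$ determines $\Sigma$ and every $A_l$ with $l\neq i$. Hence
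\[\bbI\big(A_i;(A_l)_{l\neq i}\,\big|\,\Sigma\big)=o(1).\]
It follows that
\begin{equation}\label{lower}
\bbH(B_k|\Sigma)\geq\bbH(A_1|\Sigma)-o(1)=h_0+n-2-o(1)\qquad(1\leq k\leq n),
\end{equation}
and, by the chain rule, that
\begin{equation}\label{independent}
\bbI(B_k;B_{2k}-B_k|\Sigma)=o(1)\qquad(1\leq k\leq n/2).
\end{equation}

\textbf{Step 3: Binary expansion.} The coefficient of $V_\omega$ in $B_k$ is $\omega_1+\dots+\omega_k\leq2^J$. Expanding the coefficients in base $2$, we write $B_k=U_0+\dots+U_J$, where $U_j$ is $2^j$ times a sum of distinct variables $V_\omega$. Put $\sV^*=\sV_{t-R+n+1}$. By Lemma \ref{chain}, the source $\sU_j$ defined by $U_j$ satisfies $\sU_j\preceq2^n(2^j\cdot\sV)\preceq\sV^*$. There are $q$ terms, so Lemma \ref{calculus}(v) with $\sN=q\sV^*$ gives
\[\bbH(B_k)\leq\h(q^2\sV^*)+q\,\Phi(\sV^*,q\sV^*)\leq\h(q^2\sV^*)+\h(2q\sV^*)-\h(\sV^*).\]
Since $2^i\sV^*\preceq\sV_{t-R+n+1+i}$, we conclude from (\ref{linear}) that
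\begin{equation}\label{upper}
\bbH(B_k)\leq h_0+n+3u+2+o(1)\qquad(1\leq k\leq n).
\end{equation}
By (\ref{lower}), (\ref{upper}) and the pigeonhole principle, some $k\in\{1,2,4,\dots,n/2\}$ has
\begin{equation}\label{plateau}
\bbH(B_{2k}|\Sigma)-\bbH(B_k|\Sigma)\leq\frac{3u+4}{J}+o(1)\leq\frac1{50}.
\end{equation}

\textbf{Step 4: The contradiction.} Let $\sB$ be the source defined by $B_k$ and the side variables. Let $\sY$ be its refinement by $(\Sigma,B_{2k})$, and let $Y_\tau$ denote the conditioned variables that make up $\sY$. By symmetry, $\bbH(B_{2k}-B_k|\Sigma)=\bbH(B_k|\Sigma)$. Apply Lemma \ref{BSG} to $B_k$ and $B_{2k}-B_k$, conditionally on $\Sigma$ and the side variables. By (\ref{independent}) and (\ref{plateau}),
\[\E_\tau\d(Y_\tau)\leq\frac1{25}+o(1).\]
Some $V_\omega$ has coefficient $1$ in $B_k$, so $\sV\preceq\sB$, and therefore
\begin{equation}\label{close}
\h(\sY)+\Phi(\sV,\sY)=\h(\sV+\sY)\leq\h(\sV+\sB)\leq\bbH(B_k)+1\leq h_0+\frac R2+o(1).
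\end{equation}
Also $\h(\sY)=2\bbH(B_k|\Sigma)-\bbH(B_{2k}|\Sigma)-o(1)\geq h_0$, so $\Phi(\sV,\sY)=O(1)$.

Apply Lemma \ref{minimize} to each $Y_\tau$ with the parameter $2^{1/R}$ in place of $M$, and call the resulting source $\sW_\tau$. That lemma and Lemma \ref{iterate}(ii) give
\[\Phi(Y_\tau,\sW_\tau)\leq3R\,\d(Y_\tau),\qquad\h(2^R\sW_\tau)\leq\h(\sW_\tau)+2R\,\d(\sW_\tau)\leq\h(Y_\tau)+5R\,\d(Y_\tau).\]
On the other hand, Lemma \ref{iterate}(ii) applied to $\sV$ gives
\[\h(2^R\sV)\leq\h(2^R\sW_\tau)+M^R\big(\Phi(\sV,Y_\tau)+\Phi(Y_\tau,\sW_\tau)\big).\]
We average over $\tau$, and use (\ref{linear}), (\ref{close}) and $M^R=1+o(1)$. The result is
\[h_0+R\leq h_0+\frac R2+\frac{8R}{25}+o(1),\]
which is false.
\end{proof}

It remains to pass from entropies to cardinalities.

\begin{proof}[Proof of Proposition \ref{growth}]
Take $M$ from Proposition \ref{bounded}, and write $d=\d(\sW)$. Then $\h(\sV_{s+1})-\h(\sV_s)\leq(C_1+1)e$ for every $s$. Since $2^s\sW\preceq\sV_s$, we obtain
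\begin{equation}\label{entropygrowth}
\h(k\sW)\leq\h(\sW)+O(d\log k)\qquad(k\geq2).
\end{equation}

From now on $s$ denotes a value of $S$, and $W_s$ has the law of $W$ given $S=s$. For $i\geq1$, write $4^i\sW=(N|S')$, and for $x$ in the support of $W_s$ define
\[\phi_i(s,x)=\E_{s'}\,\mathrm{D}_{\mathrm{KL}}\big(x+N_{s'}\,\big\|\,W_s+N_{s'}\big)\geq0.\]
Here $\mathrm{D}_{\mathrm{KL}}$ is the Kullback-Leibler divergence, and $W_s$ and $N_{s'}$ are independent. By Lemma \ref{iterate}(iii),
\[\E\,\phi_i(S,W)=\Phi(\sW,4^i\sW)\leq(M/2)^{2i-1}d.\]
As $M\leq2^{1/4}$, the sum $\sum_{i\geq1}2^i\phi_i(S,W)$ has mean at most $5d$. Let $P_s$ be the set of $x$ in the support of $W_s$ with $\sum_{i\geq1}2^i\phi_i(s,x)\leq5d/\epsilon$. Markov's inequality gives $\P(W\in P_S)\geq1-\epsilon$.

Fix $s$ with $P_s$ nonempty, and let $k=2^i\geq2$. Let $N^*$ be the sum of $k$ independent copies of $N$. If $y=x_1+\dots+x_k$ with each $x_l\in P_s$, compare $y+N^*$ with the sum of $N^*$ and $k$ independent copies of $W_s$, conditionally on the side variables of $N^*$. By additivity of divergence and data processing, the average divergence is at most $\sum_l\phi_i(s,x_l)\leq5d/\epsilon$.

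The second distribution does not depend on $y$, and mutual information is at most the average divergence from any fixed distribution. So if $U$ is uniform on $kP_s$, then $\Phi(U,k^3\sW)\leq5d/\epsilon$. Hence
\[\log|kP_s|\leq\h(k^3\sW)+5d/\epsilon.\]
The proposition follows from (\ref{entropygrowth}), after rounding a general $k\geq2$ up to a power of $2$.
\end{proof}

\section{Obtaining the Exponent $1+\epsilon$}
We now turn to Proposition \ref{exponent}. Fix $M\in(1,2)$. A random variable $Z$ is \textit{symmetric} if $Z$ and $-Z$ have the same law.

\begin{proposition}\label{symmetric}
For every $\epsilon>0$ there is a constant $C=C(M,\epsilon)$ such that every symmetric random variable $Z$ admits an $M$-stable source $\sW$ with
\[\Phi(\sW,Z)+\Phi(Z,\sW)\leq C\d(Z)\qquad\text{and}\qquad2\Phi(Z,\sW)-\Phi(2Z,\sW)\leq\epsilon\d(Z).\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{exponent}, assuming Proposition \ref{symmetric}]
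Let $Z$ be the independent sum of $X$, $Y$, $-X$ and $-Y$. Each of $\Phi(X,X)$, $\Phi(Y,X)$ and $\Phi(-X,X)$ is at most $D$, the last by Lemma \ref{calculus}(vi). Also $\Phi(-Y,X)\leq\Phi(-Y,-X)+\Phi(-X,X)\leq2D$. Thus $\d(Z)\leq\Phi(Z,X)\leq5D$.

Apply Proposition \ref{symmetric} with $\epsilon/5$. Then $\Phi(\sW,X)\leq\Phi(\sW,Z)+\Phi(Z,X)=O_{M,\epsilon}(D)$. The quantity
\[\Phi(X,\sW)-\Phi(X,Y+\sW)=\Phi(X,\sW)+\Phi(Y,\sW)-\Phi(X+Y,\sW)\]
is symmetric in $X$ and $Y$, and is increasing in $Y$ with respect to $\preceq$. Replacing both variables by $Z$ shows that it is at most $\epsilon D$. Since $\Phi(X,Y+\sW)\leq\Phi(X,Y)$, we are done.
\end{proof}

For the rest of the section, suppose that Proposition \ref{symmetric} fails for some $\epsilon$. For each positive integer $\nu$, choose a counterexample $Z^{(\nu)}$, in some abelian group, to the statement with $C=\nu$. Lemma \ref{minimize} shows that $\d(Z^{(\nu)})>0$. Fix a nonprincipal ultrafilter on the positive integers. For a sequence of numbers $a=(a^{(\nu)})$ in $[0,\infty)$, let $[a]\in[0,\infty]$ be the limit of $a^{(\nu)}/\d(Z^{(\nu)})$ along it. This is an entropic version of Hrushovski's coarse dimension \cite{Hrushovski}. All sources below are sequences indexed by $\nu$, and we omit the index.

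Call $\sW$ \textit{admissible} if it is $M$-stable for every $\nu$ and $[\Phi(\sW,Z)+\Phi(Z,\sW)]<\infty$. Admissible sources exist by Lemma \ref{minimize}. If $\sW$ is admissible, then so is $-\sW$, and so is $\sW+\sV$ for any stable $\sV$ with $[\Phi(\sV,Z)]<\infty$. In particular, the admissible sources are directed by $\preceq$. Define
\[\rho(\sY)=\inf_{\sW\text{ admissible}}[\Phi(\sY,\sW)].\]
We will prove that
\begin{equation}\label{goal}
\rho(2Z)=2\rho(Z).
\end{equation}
This suffices: an admissible $\sW$ with $[\Phi(Z,\sW)]<\rho(Z)+\epsilon/2$ then satisfies both conclusions of Proposition \ref{symmetric}, with $C=\nu$, for some $\nu$.

Call $\sY$ \textit{negligible} if $\rho(\sY)=0$. An admissible $\sW$ has $[\d(\sW)]<\infty$, so it is negligible by Lemma \ref{iterate}(iii). Summands, refinements and negatives of negligible sources are negligible. By Lemma \ref{calculus}(v), if $(U|S)$ and $(U'|S)$ are negligible, then so is $(U+U'|S)$, whatever the dependence between $U$ and $U'$.

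\begin{lemma}\label{weakgrowth}
If $[\Phi(\sY,Z)]<\infty$, then $\rho(2\sY)\geq M\rho(\sY)$.
\end{lemma}
\begin{proof}
Let $\sW$ be admissible. Apply Lemma \ref{minimize} to $\sY+\sW$, obtaining refinements $\sU_i=(Y_i+W_i|S_i,T_i)$ for $i=1,2$. As before, we generate $T_i$ from $(Y_i+W_i,S_i)$. The cost of $\sU_i$ is then $a_i+b_i$, where
\[a_i=\bbI(Y_i;T_i|S_i),\qquad b_i=\bbI(W_i;T_i|S_i,Y_i).\]
The refinement $(W_i|S_i,T_i,Y_i)$ of $\sW$ has cost $b_i$. Conditioning on $Y_1,Y_2$ and using the stability of $\sW$, we get
\[\h(\sU_1+\sU_2)\geq\h(2\sW)-\frac M2(b_1+b_2).\]
Together with (\ref{minimality}), this gives $\frac M2(a_1+a_2)\leq\Phi(2\sY,2\sW)$. After relabelling, $a_1\leq\Phi(2\sY,\sW)/M$.

Now $\sU_1+\sU_2$ is stable and $\Phi(\sU_i,Z)\leq\Phi(\sY,Z)+\Phi(\sW,Z)$. So $\sU_1+\sU_2+\sW$ is admissible, and $\sU_1$ is negligible. The refinement $(W_1|S_1,T_1)$ of $\sW$ is negligible as well, and hence so is their difference $(Y_1|S_1,T_1)$. This is a refinement of $\sY$ with cost $a_1$, so Lemma \ref{calculus}(iv) gives $\rho(\sY)\leq[a_1]\leq[\Phi(2\sY,\sW)]/M$. Take the infimum over $\sW$.
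\end{proof}

Next we extend $\rho$ to several variables at once. Let $Z_1,Z_2,\dots$ be independent copies of $Z$. A \textit{form} is a finite integer combination of the $Z_i$, with coefficients independent of $\nu$. Given a finite list $\cF$ of forms and an admissible $\sW$, let $\cF^{\sW}$ be the list obtained by adding an independent copy of $W$ to each entry, together with the side variables of these copies. Define
\[\rk_{\sW}(\cF)=\big[\bbI\big((Z_i)_i;\cF^{\sW}\big)\big],\qquad\rk(\cF)=\inf_{\sW\text{ admissible}}\rk_{\sW}(\cF).\]
By data processing, $\rk_{\sW}$ decreases as $\sW$ increases, so the infimum is a limit along the directed set of admissible sources. For any further form $F$,
\begin{equation}\label{sandwich}
\rk(\cF,F)\leq\rk_{\sW}(\cF)+\rho\big((F|\cF^{\sW})\big)\leq\rk_{\sW}(\cF,F).
\end{equation}
Indeed, if we observe $F$ with an admissible noise $\sW'$ in addition to $\cF^{\sW}$, then by the chain rule the information increases by $\Phi((F|\cF^{\sW}),\sW')$. Raising all the noises to $\sW+\sW'$ gives the first inequality, and taking $\sW'=\sW$ gives the second.

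\begin{lemma}\label{rank}
The function $\rk$ is finite, monotone and submodular. It is unchanged by permuting the $Z_i$ or changing their signs, and it is additive over lists that involve disjoint sets of variables. Moreover, $\rk(\cF)$ depends only on the integer span of $\cF$.
\end{lemma}
\begin{proof}
The mutual information defining $\rk_{\sW}(\cF)$ is the joint entropy of the noisy forms given the side variables, minus $|\cF|\h(\sW)$. So each $\rk_{\sW}$ has the stated monotonicity, submodularity, symmetry and additivity, and these pass to the limit. Suppose that $F$ lies in the span of $\cF$. Given $\cF^{\sW}$, the form $F$ differs by a known amount from an integer combination of the noises. Thus $(F|\cF^{\sW})$ is negligible, and (\ref{sandwich}) gives $\rk(\cF,F)=\rk(\cF)$. Finally, a list of forms in $m$ variables has rank at most $\rk(Z_1,\dots,Z_m)=m\rho(Z)<\infty$.
\end{proof}

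A \textit{node} is a formal expression $P=(F|\cF)$, where $F$ is a sum of distinct variables $Z_i$ and $\cF$ is a list of forms, called the conditions. Its rank is $r(P)=\rk(\cF,F)-\rk(\cF)$. By submodularity, enlarging the span of the conditions can only lower the rank. Given nodes $P=(F|\cF)$ and $Q=(F'|\cF')$, we rename their variables to make them disjoint, and set
\[P+Q=(F+F'|\cF,\cF'),\qquad P\wedge Q=(F|\cF,\cF',F-F').\]
We write $P^+=P+P$ and $P^-=P\wedge P$, and read longer superscripts from left to right.

\begin{lemma}\label{nodes}
All nodes $P,P',Q$ satisfy the following.
\begin{enumerate}
\item[(i)] $r(P+Q)+r(P\wedge Q)=r(P)+r(Q)$, and $r(P+Q)\geq\max(r(P),r(Q))$.
\item[(ii)] $r(P+P'+Q)-r(P'+Q)\leq r(P+Q)-r(Q)$.
\item[(iii)] $2r(P^-)\leq r(P^{+-})+r(P^{--})$.
\item[(iv)] $r(P^+)\geq Mr(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $r(P\wedge Q)=\rk(\cF,\cF',F,F')-\rk(\cF,\cF',F-F')$. Changing the signs of the variables of $Q$ replaces $F-F'$ by $F+F'$ without changing the span of $\cF'$. The identity now follows from additivity. The inequality follows from $r(P\wedge Q)\leq r(P)$ and symmetry.

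(ii) Let $F,F',F''$ be the forms of $P,P',Q$, and work relative to all three lists of conditions. The lists $(F+F'',F')$ and $(F,F'+F'')$ each have $F+F'+F''$ in their span, and together they span $F,F',F''$. Submodularity and additivity give
\[r(P+P'+Q)+r(P)+r(P')+r(Q)\leq r(P+Q)+r(P')+r(P)+r(P'+Q).\]

(iii) Take four copies $(F_i|\cF_i)$ of $P$. Omitting the lists $\cF_i$, which occur in both nodes, we have
\[P^{-+}=(F_1+F_2|F_1-F_3,F_2-F_4),\qquad P^{+-}=(F_1+F_2|F_1+F_2-F_3-F_4).\]
So $r(P^{-+})\leq r(P^{+-})$. By (i), $2r(P^-)=r(P^{-+})+r(P^{--})$.

(iv) Let $\sY_{\sW}$ be the source $(F|\cF^{\sW})$. Then $[\Phi(\sY_{\sW},Z)]\leq[\Phi(F,Z)]<\infty$. By (\ref{sandwich}), $\rho(\sY_{\sW})\to r(P)$ as $\sW$ increases. The corresponding source for $P^+$ is $2\sY_{\sW}$, so $\rho(2\sY_{\sW})\to r(P^+)$. Now apply Lemma \ref{weakgrowth}.
\end{proof}

These four properties leave no room for a doubling ratio strictly between $1$ and $2$.

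\begin{proposition}\label{dichotomy}
Every node $P$ has $r(P^-)=0$.
\end{proposition}
\begin{proof}
Suppose not, and let $\sigma>0$ be the supremum of $r(P^-)/r(P)$ over nodes of positive rank. By Lemma \ref{nodes}(i) and (iv), $\sigma\leq2-M<1$. Call a sequence of nodes \textit{extremal} if this ratio tends to $\sigma$.

Along an extremal sequence, $r(P^+)/r(P)\to2-\sigma$, and Lemma \ref{nodes}(iii) gives
\[r(P^{+-})+r(P^{--})\geq\sigma\big(r(P^+)+r(P^-)\big)-o(r(P)).\]
Since $r(P^{+-})\leq\sigma r(P^+)$ and $r(P^{--})\leq\sigma r(P^-)$, the sequences $P^+$ and $P^-$ are also extremal. By induction, if $P_{a,b}$ is obtained from $P$ by $b$ minus operations followed by $a$ plus operations, then
\begin{equation}\label{selfsimilar}
r(P_{a,b})/r(P)\to(2-\sigma)^a\sigma^b.
\end{equation}

We now bound $r(P_{a,b})$ in a second way. Using $j$ copies $(F_i|\cF_i)$ of $P$, let
\[Q_j=(F_1|\cF_1,\dots,\cF_j,F_1-F_2,\dots,F_1-F_j).\]
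Then $Q_{j+1}=Q_j\wedge P$. Lemma \ref{nodes}(i) and (ii) show that the sum $kQ_j$ of $k$ copies of $Q_j$ satisfies
\[r(kQ_j)\leq r(kQ_j+P)\leq r(P)+k\big(r(Q_j+P)-r(P)\big)=r(P)+k\big(r(Q_j)-r(Q_{j+1})\big).\]
The nodes $P_{0,b}$ and $Q_{2^b}$ have the same form and the same span of conditions. For $b\geq1$, choose $2^{b-1}\leq j<2^b$ with $r(Q_j)-r(Q_{j+1})\leq2^{1-b}r(P_{0,b-1})$. Since $Q_{2^b}$ has more conditions than $Q_j$,
\[r(P_{a,b})\leq r(2^aQ_j)\leq r(P)+2^{a+1-b}r(P_{0,b-1}).\]
Put $x=\sigma/2\in(0,1/2)$. Passing to the limit with (\ref{selfsimilar}), we find
\begin{equation}\label{numerical}
2^{a+b}(1-x)^ax^b\leq1+2^ax^{b-1}\qquad(a\geq0,\ b\geq1).
\end{equation}

Take $a=\lfloor b\log_2(1/x)\rfloor$, so that $1/2<2^ax^b\leq1$. The right side of (\ref{numerical}) is at most $1+1/x$. The left side is at least $2^{\theta b-1}$, where $\theta=1-\log_2(x)\log_2(1-x)$. It therefore suffices to show that $\theta>0$, and let $b\to\infty$.

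The derivative of $\log(x)\log(1-x)$ has the sign of $(1-x)\log(1-x)-x\log x$. This function vanishes at $0$ and $1/2$ and is strictly concave between them, so it is positive there. Hence $\log_2(x)\log_2(1-x)$ is strictly increasing on $(0,1/2]$. It equals $1$ at $x=1/2$, so $\theta>0$.
\end{proof}

Applying Proposition \ref{dichotomy} and Lemma \ref{nodes}(i) to the node $(Z_1|\emptyset)$ gives (\ref{goal}). This proves Proposition \ref{symmetric}, and with it Theorems \ref{asymmetric} and \ref{main}.

\section{Barriers to Further Progress}
We close with two limitations of the argument.

\textbf{Barrier 1: The constant $C_\epsilon$.} Because we argue with an ultrafilter, we obtain no explicit value for $C_\epsilon$. In $\mathbb{F}_2^n$, Cohen and Zakharov prove Theorem \ref{CZtheorem} with an implied constant $\epsilon^{-O(1/\epsilon)}$. It would be interesting to have a comparable bound in general, and to decide whether Theorem \ref{main} holds with $\epsilon=0$.

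\textbf{Barrier 2: From growth to progressions.} The order of growth in Theorem \ref{main} is optimal, but the progression in Corollary \ref{structure}(ii) has extra factors of $\log^2d$ in its dimension and in the logarithm of its size. So we do not prove the Polynomial Freiman-Ruzsa conjecture for convex progressions. By Theorem \ref{main} and Ruzsa's covering lemma, that conjecture would follow if every set $X$ with polynomial growth of order $d\geq1$ could be covered by $\exp(O(d))$ translates of a convex coset progression of dimension $O(d)$ and size at most $\exp(O(d))|X|$.

\appendix
\section{Entropy Estimates}\label{appendix}
The inequalities below are standard for random variables; see \cite{Tao,GMT}. The inequality in (ii) goes back to Kaimanovich and Vershik \cite{KV}. We include short proofs for sources.

\begin{lemma}\label{calculus}
Let $\sX,\sY,\sN$ be sources.
\begin{enumerate}
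\item[(i)] $\Phi(\sX,\sN)\geq0$ and $\h(\sX)\leq\h(\sN)+\Phi(\sX,\sN)$.
\item[(ii)] $\Phi(\sX+\sY,\sN)=\Phi(\sX,\sN)+\Phi(\sY,\sX+\sN)$ and $\Phi(\sY,\sX+\sN)\leq\Phi(\sY,\sN)$.
\item[(iii)] $\Phi(\sX,\sN)\leq\Phi(\sX,\sY)+\Phi(\sY,\sN)$.
\item[(iv)] If $\sX'$ is a refinement of $\sX$ with cost $c$, then $\Phi(\sX',\sN)\leq\Phi(\sX,\sN)\leq\Phi(\sX',\sN)+c$.
\item[(v)] If $U_1,\dots,U_m,S$ have any joint distribution, then
\[\Phi\big((U_1+\dots+U_m|S),m\sN\big)\leq\sum_{j=1}^m\Phi\big((U_j|S),\sN\big).\]
\item[(vi)] For random variables $X$ and $Y$, we have $\Phi(-X,X)\leq\Phi(X,Y)+\Phi(Y,X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Throughout, we condition on the side variables of the given sources. Part (i) holds because an independent sum has at least the entropy of each summand. The identity in (ii) is immediate, and the inequality is data processing. For (iii), use
\[\Phi(\sX,\sN)\leq\Phi(\sX+\sY,\sN)=\Phi(\sY,\sN)+\Phi(\sX,\sY+\sN)\]
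and then (ii). In (iv), the difference $\Phi(\sX,\sN)-\Phi(\sX',\sN)$ equals $\bbI(X+N;T)$, which lies between $0$ and $\bbI(X;T)=c$. In (v), let $N_j$ be independent copies of $N$. The left side is at most
\[\bbI\big((U_j)_j;(U_j+N_j)_j\big)\leq\sum_j\big(\bbH(U_j+N_j)-\bbH(N_j)\big).\]
For (vi), take $X,X',Y$ independent, with $X'$ a copy of $X$. Then
\[2\bbH(X+Y)\geq\bbH(X+Y,X'+Y)=\bbH(X-X')+\bbH(X+Y|X-X')\geq\bbH(X-X')+\bbH(Y).\qedhere\]
\end{proof}

We also need the entropic Balog-Szemer\'edi-Gowers lemma of Tao \cite{Tao}, in the form given in \cite[Lemma A.2]{GGMT}.

\begin{lemma}\label{BSG}
Let $U,V$ be jointly distributed $G$-valued random variables, and let $U_z$ have the law of $U$ given $U+V=z$. Then
\[\E_z\d(U_z)\leq3\bbI(U;V)+2\bbH(U+V)-\bbH(U)-\bbH(V).\]
\end{lemma}
\begin{proof}
Let $(U_1,V_1)$ and $(U_2,V_2)$ be conditionally independent copies of $(U,V)$ given $Z=U+V$. Their joint entropy is $2\bbH(U,V)-\bbH(Z)$. The variable $U_1-V_2=U_2-V_1$ is determined by each of $(U_1,V_2)$ and $(U_2,V_1)$, so submodularity gives
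\[\bbH(U_1-V_2)+2\bbH(U,V)-\bbH(Z)\leq2\bbH(U)+2\bbH(V).\]
Hence $\bbH(U_1+U_2|Z)=\bbH(U_1-V_2|Z)\leq\bbH(Z)+2\bbI(U;V)$. Subtracting $\bbH(U|Z)=\bbH(U,V)-\bbH(Z)$ completes the proof.
\end{proof}

\end{document}
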